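\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\bW}{\overline W}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Typical orbits are unstable\\ in the very eccentric three--body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\footnotesize
We consider the planar or spatial three--body problem with a sun, a light inner planet, and a planet of small mass $\eps$ on a very elongated outer orbit. We prove that, in an open region of phase space, all but an arbitrarily small fraction of the orbits, in Lebesgue measure, are globally unstable. However tight the inner ellipse is at the start, within $O(\eps^{-2})$ outer revolutions it either comes arbitrarily close to the outer orbit or grows beyond any given size. In the plane we also derive from Newton's equations a Fokker--Planck equation for the semi--major axis and the amplitude of perihelion librations.
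\end{abstract}

\tableofcontents

\section{Introduction}

We study a sun and two planets, in the plane or in space. The outer planet has a small mass $\eps$ and a very elongated orbit. The inner planet is much lighter. The two orbits are initially disjoint, and the inner one may be as tight as one wishes. At each return the outer planet changes the inner ellipse by $O(\eps)$. We ask where these changes lead when the initial datum is picked at random.

Averaging over the inner mean anomaly gives a first answer: the semi--major axis is constant, and the ellipse slowly changes its shape. In a planar problem averaged in this way, Pinzari \cite{P20} found {\it perihelion librations}. Along these motions the apsidal line oscillates, while the ellipse periodically collapses to a segment and reopens with the opposite orientation. She asked whether the full problem displays Arnold instability, and what happens in space; see also the numerical study \cite{DDP}. Behind these questions stand Arnold's conjecture that the three--body problem is unstable \cite{A64} and Herman's question on its wandering set \cite{H}.

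Unstable orbits are now known in the restricted elliptic problem \cite{DKRS,GPS,CG23}, in the spatial four--body problem \cite{CFG1,CFG2}, and in the full planar three--body problem \cite{CG25,GP}. These works construct particular orbits. The diffusion limits of \cite{CG23,GKMR} concern measures which are singular with respect to Lebesgue measure. For sets of large measure, what is known is the opposite behaviour, given by {\sc kam} theory \cite{A63,F,CP}. As far as we know, a drift of order one had not been proved for a fraction of the orbits which stays positive as the perturbation tends to zero. Here we prove a global drift for a fraction arbitrarily close to one.

\medskip\noindent
Let the masses be $m_0,m_1,m_2$, with $m_0+m_1=1$, and let $d\in\{2,3\}$. We denote by $x\in\R^d$ the inner Jacobi vector and by $\tilde y=(1+m_2)^{1/3}y$ the outer one. With $\eps=m_2$ and $\mu=(1+m_2)^{1/3}m_0m_1$, Newton's equations are
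\begin{equation}\label{eq}
\ddot x=-\frac{x}{|x|^3}+\eps\nabla_xR,\qquad \ddot y=-\frac{y}{|y|^3}+\mu\nabla_yR,
\end{equation}
where
\[
R=\frac1{m_0m_1}\Big(\frac{m_1}{|\tilde y-m_0x|}+\frac{m_0}{|\tilde y+m_1x|}-\frac1{|\tilde y|}\Big).
\]
The function $R$ is $O(|x|^2|y|^{-3})$ for large $y$, and is analytic in $(\mu,\eps)$ near zero. At $\mu=\eps=0$ it equals
\[
R_0=\frac1{|x-y|}-\frac1{|y|}-\frac{x\cdot y}{|y|^3}.
\]
Let $z$ be the oriented osculating ellipse of $x$, with semi--major axis $a=\Lambda^2$ and eccentricity $e\le1$. Let $w$ be the oriented parabola with the same angular momentum and pericentre direction as the osculating orbit of $y$, and let $q$ be its pericentre distance. We call $\cD$ the set of pairs $(z,w)$ which do not intersect. We fix an open set $U$, relatively compact in $\cD$, with boundary of measure zero. Our assumptions involve a large exponent $K$.

\begin{itemize}
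\item[$A_1)$] The outer semi--major axis is initially between $A$ and $2A$, where $A\ge\eps^{-K}$.
\item[$A_2)$] The inner mass satisfies $0\le\mu\le\eps^2/A$.
\item[$A_3)$] The initial datum is distributed according to the normalized Lebesgue measure on the open set where $A_1)$ holds, $(z,w)\in U$, and the outer mean anomaly is in $(\pi/2,3\pi/2)$.
\end{itemize}
We write $(z_n,w_n)$ and $a_n$ for the elements at the outer apocentre which follows the $n$--th pericentre passage. The index $n=0$ refers to the initial datum.

\begin{theorem}[Typical instability]\label{main}
Let $d=2$ or $3$. There is an open set $\cC\subset\cD$ with the following properties.
\begin{itemize}
\item[\rm(i)] For almost every shape and orientation of the ellipse, $(z,w)\in\cC$ as soon as $a/q$ is small enough. The set $\cC$ also contains pairs with $a/q$ arbitrarily large.
\item[\rm(ii)] Let $\overline U\subset\cC$ and $M,\delta>0$. There are $K$ and $t$ such that, for all small $\eps$, under $A_1)$--$A_3)$,
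\[
\mathbb P\Big(a_n\ge M\ \text{ or }\ \operatorname{dist}(z_n,w_n)\le1/M\ \text{ for some } n\le t\eps^{-2}\Big)\ge1-\delta .
\]
\end{itemize}
\end{theorem}

For $M$ large, either alternative forces $a$ to reach about $q/2$ at least. Starting from a small $a/q$, the semi--major axis of a typical orbit is therefore multiplied by an arbitrarily large factor. The time scale $\eps^{-2}$ is optimal (Remark~\ref{sharp}).

In the plane we can describe the motion itself. Let $p$ denote a Keplerian motion $x_p(t)$ on $z$, and let $y_w(t)$ be the motion on $w$ with pericentre at $t=0$. The {\it Melnikov potential} is
\begin{equation}\label{W}
W(p,w)=\int_{\R}R_0\big(x_p(t),y_w(t)\big)\,dt .
\end{equation}
Its average $\bW(z,w)$ over the phase of $p$ is the partially averaged Newtonian potential of \cite{P19,P20}, deprived of its first two multipoles and integrated along $w$. We call {\it secular flow} the Hamiltonian flow of $\bW$ at fixed $w$. For $d=2$ it moves $z$ on the sphere $\{\Lambda={\rm const}\}$.

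A {\it secular chart} is an open subset of $\{2a<q\}$ analytically fibred by closed non--constant secular orbits, whose base $\Delta$ has coordinates $(I,w)$. Here $I=(\Lambda,J)$, and $2\pi J$ is the symplectic area enclosed by the orbit. We put
\begin{equation}\label{gen}
D_{ij}=\big\langle\{I_i,W\}\{I_j,W\}\big\rangle,\qquad \mathcal L=\frac12\sum_{i,j=1}^2\partial_{I_i}\big(D_{ij}\,\partial_{I_j}\big),
\end{equation}
where the average is over the phase and the secular orbit.

\begin{theorem}[Diffusion of perihelion librations]\label{main2}
Let $d=2$, let $\overline U$ be contained in a secular chart, and let $\Delta_0\subset\Delta$ be compact. There is $K$ such that the following holds under $A_1)$--$A_3)$ as $\eps\to0$.
\begin{itemize}
\item[\rm(i)] The process $(I,w)(z_n,w_n)$, $n=t\eps^{-2}$, linearly interpolated, converges to the diffusion with generator $\mathcal L$ and constant $w$. Precisely, expectations converge for every bounded continuous functional of the path on a finite time interval which vanishes on paths leaving $\Delta_0$.
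\item[\rm(ii)] For fixed $t$ and with probability tending to one, up to $n=t\eps^{-2}$ or to the exit from $\Delta_0$, the sequence $z_n$ follows a secular orbit within $o(1)$ on each window of $O(1/\eps)$ revolutions.
\end{itemize}
Moreover, for small $a/q$ there is a secular chart made of perihelion librations, on which $D_{\Lambda\Lambda}$ and $D_{JJ}$ are positive almost everywhere.
\end{theorem}

Thus typical orbits of the full problem in that chart perform a number of perihelion librations of order $1/\eps$, while the amplitude diffuses.

\smallskip\noindent
Two comments are in order. The first is about the mechanism. We are in the regime of overlapping resonances \cite{C}, where the inner phase is randomized between two passages. Astronomers postulate this randomization in models of comets and triple stars \cite{MK,S}. We prove it, but it does not imply Theorem~\ref{main}, because the resulting random walk might be confined by invariant hypersurfaces. We exclude this by showing that, for every value of $a/q$, there are ellipses on which the passages act in all directions. The reason is that the high harmonics of $W$ are there governed by the indirect term of $R_0$, which is explicit.

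The second is about the limits of the result. The heavy mass belongs here to the inner pair, whereas in \cite{P20} it is the outer body. We do not construct transition chains along the separatrices of that paper, and we stop at orbit crossing without proving escape. We leave three questions.
\begin{itemize}
\item[$\rm Q_1)$] Does $\cC$ have full measure in $\cD$?
\item[$\rm Q_2)$] Is the inner planet typically ejected after the orbits have crossed?
\item[$\rm Q_3)$] Does Theorem~\ref{main} hold for fixed $\eps$, or for a light binary orbiting a heavy mass?
\end{itemize}
Section~\ref{review} collects classical facts. Section~\ref{deeper} studies $W$, defines $\cC$ and proves Theorem~\ref{main}(i). Section~\ref{tools} describes one passage and states the random phase theorem, which is proved in Appendix~\ref{app}. Sections~\ref{proof1} and~\ref{proof2} complete the proofs of the two theorems.

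\section{Review of classical facts}\label{review}

We write $\br\tau=1+|\tau|$. The letters $c,C$ denote positive constants. Our manifolds are real algebraic, and we use the ambient distance on their complexifications.

\subsection{The inner orbit}

Put $r=|x|$. Moser's map \cite{M} sends a state of Keplerian energy $-1/(2\Lambda^2)$ to $p=(\Lambda,v)$, where $v=(\alpha,\beta)$ is the orthonormal pair in $\R^d\times\R$
\[
\alpha=(\bar\alpha,\alpha_0)=\Big(\frac{r\dot x}\Lambda,\,1-\frac ra\Big),\qquad
\beta=(\bar\beta,\beta_0)=\Big((x\cdot\dot x)\dot x-\frac xr,\,-\frac{x\cdot\dot x}\Lambda\Big).
\]
Let $V$ be the manifold of all orthonormal pairs and $P=(0,\infty)\times V$. The points with $\alpha_0=1$ are the collisions. The functions $r=a(1-\alpha_0)$ and $x=-a(\beta_0\bar\alpha+(1-\alpha_0)\bar\beta)$ are polynomial on $P$.

Let $\varphi_\theta$ be the circle action generated by the vector field $\partial$, with $\partial\alpha=\beta$ and $\partial\beta=-\alpha$. In the time $s$ given by $dt=\Lambda r\,ds$, the equation $\ddot x=-x/r^3+F$ becomes
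\begin{equation}\label{reg}
p'=\partial+\mathcal Y(p)F ,
\end{equation}
with $\mathcal Y$ polynomial. This follows by differentiating the formulae above. When $F=0$ we have $t=\Lambda^3(s+\beta_0)+{\rm const}$, which is Kepler's equation.

The Ligon--Schaaf map $p\mapsto\varphi_{\beta_0(p)}p$ conjugates the Kepler flow to $\varphi_{t/\Lambda^3}$. It carries the symplectic form to an analytic form $\omega$ on $P$, for which $\Lambda$ generates the circle action \cite{LS,HL}. Its Jacobian is $1-\alpha_0$. We denote by ${\rm vol}$ the volume of $\omega$, and by $x_p$ the Keplerian motion whose Ligon--Schaaf point at $t=0$ is $p$. The space of ellipses is $P/S^1=(0,\infty)\times Z$, with $Z=S^2$ if $d=2$ and $Z=S^2\times S^2$ if $d=3$. We choose the sign of the Poisson bracket so that $\dot\Phi=\eps\{\Phi,R\}$ for functions $\Phi$ of the ellipse. Then $\{\Lambda,W\}=\partial W$.

We continue solutions through inner collisions by \eqref{reg}. This affects only a null set of initial data.

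\subsection{The outer orbit}

Let $E$ be the Keplerian energy of $y$, $T=2\pi(-2E)^{-3/2}$ its period, and $\tau$ the time from pericentre. The pair $(\tau,E)$ and the Delaunay variables of $w$ are canonical. If $\widehat R(x,E,w,\tau)$ denotes $R$ in these variables, then
\begin{equation}\label{outer}
\dot E=\mu\,\partial_\tau\widehat R,\qquad\dot\tau=1-\mu\,\partial_E\widehat R,\qquad \dot w=O\big(\mu|\partial_w\widehat R|\big).
\end{equation}

\begin{lemma}\label{size}
Let $\cK\subset\cD$ be compact. There are $c,C$ as follows. Let $(z,w_*)\in\cK$, $x_*\in z$, $-c\le E_*\le0$, and let $\tau_*$ be real with $|\tau_*|\le\frac34T(E_*)$, where $T(0)=\infty$. Then $\widehat R$ is holomorphic and bounded by $C\br{\tau_*}^{-2}$ for
\[
|x-x_*|,\ |w-w_*|,\ |\mu|,\ |\eps|\le c,\qquad|\tau-\tau_*|\le c\br{\tau_*},\qquad|E-E_*|\le c\br{\tau_*}^{-2/3}.
\]
For $E=0$, $w=w_*$ and $a=1$, the constants can be taken independent of $q\ge3$.
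\end{lemma}

\begin{proof}
For bounded $\tau_*$ this follows from compactness. For large $\tau_*$, rescale lengths by $|\tau_*|^{2/3}$ and time by $|\tau_*|$. The new time is $\pm1$, the new energy is bounded, and the new angular momentum is small. In universal variables, the position is an analytic function of the time, the energy, the pericentre direction and the angular momentum, the value zero included, as long as the body is away from the centre. The rescaled real parameters lie in a compact set where this is the case. So $y/|\tau_*|^{2/3}$ stays in a small complex neighbourhood of a compact subset of $\R^d\setminus\{0\}$, and $R=O(|y|^{-3})$ gives the bound. For the last assertion, on a parabola with $q\ge3$ we have $|y(\tau_*)|\ge\max(3,\br{\tau_*}^{2/3}/C)$ and $|y(\tau)-y(\tau_*)|\le Cc\,|y(\tau_*)|$, while $|x_*|\le2$.
\end{proof}

Writing \eqref{W} as an integral in $s$, we see from the lemma that $W$ is analytic over $\cD$.

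\subsection{The secular Hamiltonian}

Let $w$ lie in the horizontal plane $({\bf e}_1,{\bf e}_2)$, with pericentre along ${\bf e}_1$. The multipole expansion gives, in $C^2(Z)$,
\begin{equation}\label{kozai}
\bW=\frac{\pi a^2}{8q\sqrt{2q}}\big(H+O(a/q)\big),\qquad H=-1+6e^2+3j_3^2-15e_3^2 .
\end{equation}
Here $\Lambda j_3$ and $e_3$ are the vertical components of the angular momentum and of the eccentricity vector. For $d=3$, $H$ is the integrable Hamiltonian of Lidov and Kozai \cite{L,Ko}. For $d=2$, let $G$ be the signed angular momentum and $g$ the angle from ${\bf e}_1$ to the perihelion. Including the octupole,
\begin{equation}\label{oct}
\bW=\frac{\pi a^2}{8q\sqrt{2q}}\Big(2+3e^2-\frac{15a}{16q}\,e(4+3e^2)\cos g+O(a^2/q^2)\Big),\qquad e^2=1-\frac{G^2}{\Lambda^2}.
\end{equation}

\section{A deeper look at the Melnikov potential}\label{deeper}

\begin{proposition}\label{nonconst}
Neither $\partial W$ nor $\partial^2W$ vanishes identically over a component of $\cD$.
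\end{proposition}

\begin{proof}
Each component has a boundary point where the two conics meet. They meet in finitely many points, so only finitely many phases give a collision. As we approach the boundary point, $W\to\infty$ at such a phase, by Fatou's lemma and the divergence of $\int dt/|t|$. At the other phases $W$ stays bounded. Hence $\partial W\not\equiv0$, and $\partial^2W\not\equiv0$ by periodicity.
\end{proof}

In the rest of this section $w$ is fixed. All notions are invariant under similarities.

\begin{definition}
An ellipse $z$ is {\it steerable} if, at a point $p$ over $z$, the differentials of $\Lambda$ and of the functions $W\circ\varphi_\theta$, $\theta\in\R$, span $T_p^*P$. This is an open condition. We define $\cC$ as the set of $(z,w)\in\cD$ whose secular orbit meets a connected component of the steerable set on which $a$ is unbounded.
\end{definition}

The set $\cC$ is open. To test steerability we look at the high harmonics of $W$ and at its complex singularities, in the spirit of Poincar\'e \cite[Ch.~VI]{Po}.

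\subsection{Harmonics}

Take $a=1$, and let $u$ and $\ell=u-e\sin u$ be the eccentric and mean anomalies. A vector tangent to $\{\Lambda=1\}$ corresponds to a periodic Jacobi field $\delta x(\ell)$ of the Kepler problem. If it annihilates all the functions $W\circ\varphi_\theta$, then taking Fourier coefficients in $\theta$ gives
\begin{equation}\label{harm}
\oint e^{-ik\ell}\,\Psi_k(x)\cdot\delta x\,d\ell=\Psi_k(0)\cdot\oint e^{-ik\ell}\,\delta x\,d\ell\qquad(k\ge1),
\end{equation}
where
\[
\Psi_k(x)=\int_\R e^{ikt}\,(y-x)\,Q^{-3/2}\,dt,\qquad Q=(x-y)\cdot(x-y),\qquad y=y_w(t).
\]
The two sides of \eqref{harm} come from the direct and the indirect term of $R_0$. The ellipse is steerable if \eqref{harm} implies $\delta x=0$.

The parabola is $y=q(1-\sigma^2,2\sigma,0)$, $t=\kappa(\sigma+\sigma^3/3)$, with $\kappa=\sqrt{2q^3}$. Put $x_\pm=x_1\pm ix_2$, $t_*=2\kappa/3$ and $s=1+i\sigma$. Then
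\begin{equation}\label{Q}
\begin{gathered}
y_+=qs^2,\qquad y_-=q(2-s)^2,\qquad i(t-it_*)=\kappa(s^2-s^3/3),\\
Q=(x_+-y_+)(x_--y_-)+x_3^2 .
\end{gathered}
\end{equation}
In the strip $0\le\Im t\le t_*$ we have $0\le\Re s\le1$, $\Re(s^2-s^3/3)\ge0$ and $|t-it_*|\asymp\kappa|s|^2\br s$.

Since $y/|y|^3=-\ddot y$, we have $\Psi_k(0)=ik\int e^{ikt}\,(dy/d\sigma)\,d\sigma$. On the line $\sigma=i+\xi$ the exponent is $-kt_*-k\kappa\xi^2+ik\kappa\xi^3/3$. Moving the integral there,
\begin{equation}\label{dipole}
\Psi_k(0)=B_k\Big((1,i,0)+O\big((k\kappa)^{-1/2}\big)\Big),\qquad B_k=2q\sqrt{\pi k/\kappa}\;e^{-kt_*}\asymp q^{1/4}k^{1/2}e^{-kt_*}.
\end{equation}

\subsection{Segments of any length}

\begin{proposition}\label{segments}
For every $M$ there is $\varrho>0$ such that every rectilinear ellipse $x=r\nu$, $|\nu|=1$, with $a/q\le M$ and $|\nu+{\bf e}_1|<\varrho$ is steerable, provided $\nu_3\ne0$ when $d=3$.
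\end{proposition}

\begin{proof}
Here $r=1-\cos u$ and $\ell=u-\sin u$. The Jacobi fields at fixed $\Lambda$ are
\begin{equation}\label{jacobi}
\delta x=\lambda\,\dot r\,\nu+\sin u\;\xi+r\,\xi',\qquad\lambda\in\R,\quad\xi,\xi'\perp\nu .
\end{equation}
They correspond to shifting the phase, opening the segment and rotating it. The $k$--th Fourier coefficients in $\ell$ of $\dot r$, $\sin u$ and $r$ have exact orders
\begin{equation}\label{orders}
k^{-2/3},\qquad k^{-4/3},\qquad k^{-5/3},
\end{equation}
because $J_k(k)\asymp k^{-1/3}$ and $J_k'(k)\asymp k^{-2/3}$ for the Bessel functions.

We estimate $\Psi_k(r\nu)$. For $\nu=-{\bf e}_1$ we have $Q=(r+qs^2)(r+q(2-s)^2)$. In the strip $0\le\Im t\le t_*$ the second factor does not vanish. The first vanishes only for $r=s=0$, because $s$ cannot be purely imaginary and non--zero there. Near $s=0$ we have $\Re s^2\ge-|s|^3/3$. Hence, in the strip,
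\[
|Q|\ge c\,q^2\,(r/q+|s|^2)\br s^2\qquad(0<r/q\le2M),
\]
with $c$ depending only on $M$. Changing $\nu$ by $\varrho$, or $r$ by a complex amount of size $\varrho r$, changes $Q$ by $O(\varrho\,qr\br s^2)$. So the bound persists for $\varrho=\varrho(M)$ small.

From now on constants may depend on $q$. Move the integral $\Psi_k$ to $\Im t=t_*$ and integrate by parts once. Near $s=0$ we have $|\dot y|\le C/|s|$ and $|\dot Q|\le C(1+r/|s|)$, since $\frac d{dt}(y\cdot y)=4q^2\sigma/\kappa$. The $t$--derivative of $(y-x)Q^{-3/2}$ is therefore at most
\[
C|s|^{-1}(r+|s|^2)^{-3/2}+C(r+|s|^2)^{-5/2},\qquad|s|^2\asymp|t-it_*| .
\]
It is integrable at infinity, and its total integral is $O(r^{-3/2})$. Using Cauchy's inequality in $r$,
\[
|\Psi_k(r\nu)|+r\,|\partial_r\Psi_k(r\nu)|\le Ck^{-1}r^{-3/2}e^{-kt_*}.
\]
Now $r\asymp|\ell|^{2/3}$ for $|\ell|\le\pi$. A periodic function bounded by $|\ell|^{-b}$, with derivative bounded by $|\ell|^{-b-1}$ and $0<b<1$, has Fourier coefficients $O(k^{b-1})$. We apply this with $b=2/3$ to the second term of \eqref{jacobi} and with $b=1/3$ to the third. For the first term we integrate by parts, and apply it with $b=1/3$ to $\int_1^r\Psi_k\cdot\nu\,dr$. The three terms thus contribute to the left side of \eqref{harm} at most $Ce^{-kt_*}$ times the three orders \eqref{orders}.

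By \eqref{dipole}, their contributions to the right side carry an additional factor $k^{1/2}$. Let $k\to\infty$. The leading order gives $\lambda\nu_+=0$, so $\lambda=0$. The next gives $\xi_+=0$, so $\xi=0$, because $\nu^\perp$ contains no vertical vector. The last gives $\xi'=0$ in the same way.
\end{proof}

\subsection{Tight ellipses}

Let ${\bf f}=(\cos\iota,0,\sin\iota)$, and consider the ellipses
\[
x=(\cos u-e)(\cos\phi\,{\bf f}+\sin\phi\,{\bf e}_2)+b\sin u\,(-\sin\phi\,{\bf f}+\cos\phi\,{\bf e}_2),\qquad e=\sqrt{1-b^2},
\]
with $|b|<1$ and $|\phi|<\pi/2$. If $d=3$, let $Z^\pm\subset Z$ be the set of those with $0<\pm\iota<\pi/2$. If $d=2$, put $\iota=0$ and call the resulting open set $Z^+=Z^-$. These sets are connected. They contain segments with $\nu$ arbitrarily close to $-{\bf e}_1$.

\begin{proposition}\label{tight}
Given a compact subset of $Z^\pm$, all its ellipses are steerable when $a/q$ is small enough.
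\end{proposition}

\begin{proof}
{\it Step 1: for fixed $k$, large $q$, and bounded complex $x$ with $\Re x_+\le0$,}
\begin{equation}\label{small}
|\Psi_k(x)|\le C_kB_k\big(1+\sqrt q\,|\Re x_+|\big)^{-1/2}.
\end{equation}
Consider the strip $0\le\Im t\le t_*-C_0$. There $|y_-|\ge\max(q,|y_+|)$, so
\[
Q=(x_--y_-)\big(x_+-y_++O(1/q)\big).
\]
Where $|y_+|$ exceeds a large constant, $|Q|\ge c|y_+y_-|$. Elsewhere $s=O(q^{-1/2})$, so by \eqref{Q} $y_+=\zeta+O(q^{-1/2})$, with $\zeta=i(t-it_*)/\sqrt{2q}$. Since $\Re(\zeta-x_+)\ge C_0/\sqrt{2q}$, we get $|Q|\ge cq|\zeta-x_+|$ if $C_0$ is a large constant. We may therefore move the integral to $\Im t=t_*-C_0$.

On the part of this line where $y_+$ is bounded, $|y-x||Q|^{-3/2}\le Cq^{-1/2}|\zeta-x_+|^{-3/2}$. Its integral is $O\big((|\Re x_+|+q^{-1/2})^{-1/2}\big)$. On the remaining part, the bound is $Cq^{-2}\br s^{-1}|s|^{-3}$, with $|s|\ge cq^{-1/2}$, and its integral is $O(1)$. This proves \eqref{small}.

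\smallskip\noindent
{\it Step 2: the direct term is negligible.} The form $\delta x\,d\ell$ is a trigonometric polynomial in $u$ times $du$, and $\Psi_k$ is holomorphic on bounded sets for large $q$. So on the left of \eqref{harm} we may replace $u$ by $u+iv$, with $\tanh v=b\cos\iota$. A direct computation gives
\[
\Re x_+(u+iv)=-e\cos\iota\cos\phi\,(1-e\cosh v\cos u),\qquad e\cosh v\le1 .
\]
By \eqref{small}, the left side is $o(B_k)$ as $q\to\infty$, uniformly on the compact set and for unit tangent vectors. Suppose the proposition is false. By \eqref{dipole} and compactness, some ellipse in $Z^\pm$ has a non--zero Jacobi field, at fixed $\Lambda$, with
\begin{equation}\label{on}
\oint e^{-ik\ell}\,\delta x_+\,d\ell=0\qquad\text{for all }k\ge1 .
\end{equation}

\noindent
{\it Step 3: \eqref{on} implies $\delta x=0$.} For $b=0$ this follows from \eqref{jacobi} and \eqref{orders}. Let $b\ne0$. By \eqref{on}, $\delta x_+$ extends holomorphically to $\Im\ell<0$ and tends to a constant with error $O(e^{\Im\ell})$. It is also a rational function of $e^{iu}$. For $u=\pi-iv$, $v\to+\infty$, we have $\Im\ell=-v-e\sinh v$. The rational function thus converges faster than any power of its argument, and is constant.

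So the horizontal part $\delta x_h$ is a constant vector. The horizontal part of the variational equation then reads $r^2\,\delta x_h=3(x\cdot\delta x)\,x_h$. As $x_h$ takes all directions, $\delta x_h=0$ and $x\cdot\delta x=0$. If $d=3$, this leaves $x_3\,\delta x_3=0$. Since $\iota\neq0$, we conclude that $\delta x=0$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}(i).}
The segments of Proposition~\ref{segments} form a connected set, for each sign of $\nu_3$ if $d=3$, and $a$ is unbounded on it. A compact subset of $Z^\pm$ lies in a compact connected one which contains a segment with $|\nu+{\bf e}_1|<\varrho(1)$. By Proposition~\ref{tight}, all its ellipses belong to $\cC$ for small $a/q$.

By \eqref{kozai}, the secular flow converges to the flow of $H$ as $a/q\to0$, after a change of time scale. If $d=2$, the latter turns the apsidal line uniformly whenever $0<e<1$, so almost every orbit enters $Z^+$. If $d=3$, it suffices to show that almost every orbit of $H$ crosses the hypersurface $Z^+\cup Z^-$ transversally.

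Almost every orbit lies on a two--torus invariant under rotations about the vertical axis. These tori form finitely many connected analytic families: the argument of perihelion $\omega_1$ circulates or librates, and $j_3$ has either sign. Each family borders on a separatrix \cite{L,Ko}. The node moves at a rate proportional to
\[
j_3\Big(6+\frac{30e^2\sin^2\omega_1}{1-e^2}\Big).
\]
Its advance during one period of $e$ therefore tends to infinity at the separatrix, and is not constant on the family. Hence the flow is minimal on almost every torus. Such a torus meets $Z^+\cup Z^-$: take a point whose apsidal line is not horizontal, and rotate it until its line of nodes is along ${\bf e}_2$ and $\cos\phi>0$. The flow is transverse to $Z^\pm$ because the node moves. The claim follows. \hfill$\square$

\section{Set out and analytic tools}\label{tools}

We assume $A\ge\eps^{-K}$, with $K\ge10$, and $A_2)$.

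\subsection{One passage}

Let
\[
h=\frac{|\dot x|^2}2-\frac1{|x|}-\eps R=:-\frac1{2L^2}.
\]
Then $\dot h=-\eps\,\partial_\tau\widehat R$, and $\mu h+\eps E$ is conserved. To a state $(\Lambda,v,E,w,\tau)$ we attach a {\it clock} $\psi$ and a {\it label} $X$:
\[
\psi=\frac\tau{L^3}-\beta_0(v),\qquad X=(p,w,\eta),\qquad p=(L,\varphi_{-\psi}v)\in P,\qquad\eta=AE .
\]
Without interaction, $X$ is constant and $p$ is the Ligon--Schaaf point at the time of the outer pericentre. The circle acts on labels through $p$. Put $\Theta=T(E)/L^3$. Counting $\tau$ from the next pericentre, instead of the last one, amounts to the change
\begin{equation}\label{relabel}
(X,\psi)\longmapsto(\varphi_{\Theta}X,\ \psi-\Theta).
\end{equation}
We fix a compact, circle invariant set $\cN$ of labels with $(z,w)\in\cD$ and $\eta<0$. On it $\Theta\asymp A^{3/2}$.

\begin{lemma}\label{labels}
Let $X_*\in\cN$. For real $|\psi|\le\frac23\Theta(X_*)$ and complex $|X-X_*|\le c$, the system \eqref{eq} has the form $dX/d\psi=\mathcal V(\psi,X)$, with $\mathcal V$ holomorphic in $X$ and
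\[
\Big|\frac{dp}{d\psi}\Big|\le C\big(\eps\br\psi^{-2}+\mu\br\psi^{-4/3}\big),\qquad
\Big|\frac{dw}{d\psi}\Big|\le C\mu\br\psi^{-2},\qquad\Big|\frac{d\eta}{d\psi}\Big|\le C\eps^2\br\psi^{-3}.
\]
For $\mu=0$ and $E=0$, the equation for $p$ is defined for all real $\psi$, is holomorphic also in $|\eps|\le c$, and satisfies the same bound.
\end{lemma}

\begin{proof}
From $(X,\psi)$ we recover $v$, then $\tau=L^3(\psi+\beta_0(v))$, and then $\Lambda$ from $\Lambda^{-2}=L^{-2}-2\eps\widehat R$. As $\psi$ is real, $v$ stays close to a real point, and $\tau$ stays in the domain of Lemma~\ref{size}, with $\br{\tau_*}\asymp\br\psi$. So $\Lambda=L+O(\eps\br\psi^{-2})$. Cauchy's inequalities give
\[
\nabla_x\widehat R,\ \partial_w\widehat R=O(\br\psi^{-2}),\qquad\partial_\tau\widehat R=O(\br\psi^{-3}),\qquad\partial_E\widehat R=O(\br\psi^{-4/3}).
\]
By \eqref{reg} and \eqref{outer}, in the regularized time we have $v'=\partial v+O(\eps\br\psi^{-2})$, $L'=O(\eps\br\psi^{-3})$ and $\tau'=\Lambda^3(1-\alpha_0)(1-\mu\partial_E\widehat R)$. Since $\partial\beta_0=-\alpha_0$,
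\[
\psi'=\frac{\tau'}{L^3}-\frac{3\tau L'}{L^4}-\beta_0'=1+O\big(\eps\br\psi^{-2}+\mu\br\psi^{-4/3}\big).
\]
Finally $(\varphi_{-\psi}v)'=\varphi_{-\psi}(v'-\psi'\partial v)$, and $\mu A\le\eps^2$.
\end{proof}

We call $\{\psi=-A\}$ the {\it entry section}. Let $\Sigma$ be the flow of $\mathcal V$ from $\psi=-A$ to $\psi=A$. Let $\Sigma_\eps$ be the flow from $-\infty$ to $\infty$ of the equation for $p$ with $\mu=0$ and $E=0$. By Lemma~\ref{labels}, both are holomorphic on a fixed complex neighbourhood of $\cN$, where they differ from the identity by $O(\eps)$.

\begin{lemma}\label{kick}
The map $\Sigma$ sends $p$ to $\Sigma_\eps(p)+O(\eps/A)$, and moves $w$ by $O(\mu)$. The map $\Sigma_\eps$ is symplectic, and for smooth $\Phi$
\begin{equation}\label{expand}
\Phi\circ\Sigma_\eps=\Phi+\eps\cX\Phi+\tfrac12\eps^2(\cX^2+\cX_2)\Phi+O(\eps^3),
\end{equation}
with symplectic vector fields $\cX$, $\cX_2$. If $\Phi$ is circle invariant, then $\cX\Phi=\{\Phi,W\}$. In units where $a=1$, the bounds on $\Sigma_\eps$ are uniform for $q\ge3$.
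\end{lemma}

\begin{proof}
For $|\psi|\le A$ the two equations for $p$ differ by $O((\mu+\eps|E|)\br\psi^{-4/3})$, by Cauchy's inequality in $E$. Their Lipschitz constants are integrable, and the tails $|\psi|>A$ contribute $O(\eps/A)$. This gives the first assertion.

For $\mu=0$ and $E=0$ the orbits are the characteristics of the Poincar\'e--Cartan two--form. In terms of the point $p^0=(\Lambda,\varphi_{\beta_0-\tau/\Lambda^3}v)$, this form is $\omega(p^0)\pm\eps\,d\widehat R\wedge d\tau$. On a section $\{\psi={\rm const}\}$ we have $p^0=p+O(\eps/\br\psi)$, $\widehat R=O(\br\psi^{-2})$ and $\tau=O(\br\psi)$, all on a fixed complex neighbourhood. So the restriction of the form tends to $\omega(p)$ as $\psi\to\pm\infty$, and $\Sigma_\eps$ is symplectic. Being holomorphic in $\eps$, it satisfies $\frac d{d\eps}\Sigma_\eps=(\cX+\eps\cX_2+\cdots)\circ\Sigma_\eps$ with symplectic fields. This gives \eqref{expand}.

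If $\Phi$ depends only on the ellipse, integrating $\dot\Phi=\eps\{\Phi,R\}$ gives $\cX\Phi=\int\{\Phi,R_0\}\,dt$ along the Keplerian motion. This equals $\{\Phi,W\}$, because the flow of $\Phi$ commutes with the Kepler flow. The computation is valid for $e<1$, and extends by continuity. The uniformity comes from that in Lemma~\ref{size}.
\end{proof}

\subsection{A random phase theorem}

By Lemma~\ref{labels}, between $\psi=A$ and the next entry the label changes by $O(1/A)$, apart from the rotation \eqref{relabel}. So there is a return map $\mathcal F$ from $\cN$ to the entry section. We write $X_n=\mathcal F^nX_0$. The elements $(z_n,w_n)$ are within $O(1/A)$ of those of $X_n$.

The map $\mathcal F$ is injective and preserves the flux $m$ of Lebesgue measure. Lebesgue measure is $(1-\alpha_0)\,d{\rm vol}\,dE\,d\tau\,dw$, and $dt=\Lambda^3(1-\alpha_0)\,ds$. Hence, up to a constant factor,
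\[
dm=(1+o(1))\,d{\rm vol}(p)\,dw\,d\eta .
\]
If $X_0$ has density at most $C$, then for every $n$ and every set $B$ near $\cN$
\begin{equation}\label{stat}
\mathbb P\big(X_0,\dots,X_{n-1}\in\cN,\ X_n\in B\big)\le C\,m(B).
\end{equation}

Under $A_3)$, the density of the first entry point with respect to $m$ is proportional to the time that the preceding excursion spends in the initial set. This time is at most $CT$. It equals $(\frac12+o(1))T$ or zero, except on an $O(1/A)$--neighbourhood of the boundary of $\{(z,w)\in U,\ -\frac12<\eta<-\frac14\}$. So $X_0$ has bounded density, and its law is within $o(1)$, in total variation, of the circle invariant law with density proportional to $|\eta|^{-3/2}$ on this set. As long as $(z_n,w_n)$ stays in a compact subset of $\cD$ and $n\le\eps^{-3}$, both $w$ and $\eta$ change by $o(1)$. For $\eta$ this follows from the conservation of $\mu h+\eps E$.

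\begin{theorem}\label{random}
Given $\cN$, the following holds for $K$ large and $\eps$ small. Let $X_0$ have a bounded, circle invariant density on $\cN$. On a larger probability space there are a filtration $(\mathcal G_n)$, adapted labels $Y_n$, stopped on leaving a fixed neighbourhood of $\cN$, and angles $\theta_n$, such that:
\begin{itemize}
\item[\rm(a)] $\theta_n$ is $\mathcal G_{n+1}$--measurable, uniform on the circle and independent of $\mathcal G_n$;
\item[\rm(b)] before stopping, $Y_{n+1}=\Sigma(\varphi_{\theta_n}Y_n)+O(A^{-1/2})$, modulo the circle action;
\item[\rm(c)] with probability at least $1-\eps^2$, we have $X_n=\varphi_{\theta_n}Y_n+O(A^{-1/2})$ for all $n\le\eps^{-3}$ such that $X_0,\dots,X_n\in\cN$.
\end{itemize}
\end{theorem}

\subsection{Outline of the proof}

Along a circle of labels, one passage changes $L$ by about $\eps\,\partial W$. The rotation \eqref{relabel} then stretches the circle by a factor of about $\eps A^{3/2}\partial^2W$. Away from the zeros of this factor, the image consists of many curves, each close to a full circle and almost uniformly covered. By \eqref{stat}, few orbits ever come near the zeros. This is Dolgopyat's method of standard pairs \cite{D}, in the form used by Blumenthal, De Simoi and Zhang \cite{BDZ} for the standard map with a large parameter. The details are in Appendix~\ref{app}.

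\section{Proof of Theorem~\ref{main}}\label{proof1}

It remains to prove (ii). In space the secular flow need not be integrable, so we cannot identify a limit process. Instead we show that the orbits which stay confined would define a function invariant under the flow of $W$. The use of a forward and a backward martingale is borrowed from Lyons and Zheng \cite{LZ}.

Let $U'$ be a neighbourhood of $\overline U$, relatively compact in $\cC$. For small $a_*>0$, let $\cN=\cN(a_*)$ be the set of labels with
\[
a_*\le a\le M',\qquad\operatorname{dist}(z,w)\ge1/M',\qquad-1\le\eta\le-1/8,
\]
and with $w$ in a fixed compact neighbourhood of the values it takes on $U'$. Here $M'>M$ is so large that $U'$ satisfies these conditions. The mass $m(\cN)$ is bounded independently of $a_*$. Put
\[
\mathcal A_N=\{X_0:\ X_0,\dots,X_{N-1}\in\cN\}.
\]

\noindent{\bf Step 1: confined orbits give an almost invariant function.}
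Let $N=\lfloor s\eps^{-2}\rfloor$, with $s$ fixed, and
\[
\chi=\frac1N\sum_{n<N}{\bf 1}_{\mathcal F^n\mathcal A_N}.
\]
Then $0\le\chi\le1$, $\chi$ is supported in $\cN$, and $\int\chi\Phi\,dm=\int_{\mathcal A_N}\frac1N\sum_{n<N}\Phi(X_n)\,dm$ for any $\Phi$. Let $\Phi(p,w)$ be smooth, with compact support over $\cD$. We claim that, as $\eps\to0$,
\begin{equation}\label{claim}
\Big|\int\chi\,\cX\Phi\,dm\Big|\le C_\Phi\,s^{-1/2}+o(1),
\end{equation}
with $C_\Phi$ independent of $a_*$ and $s$. By Lemma~\ref{kick}, $\Phi\circ\Sigma-\Phi=\eps\cX\Phi+O(\eps^2)$. We treat separately the circle average of $\Phi$ and the remainder.

If $\Phi$ is circle invariant, then $\Phi(\Sigma X_n)=\Phi(X_{n+1})+O(1/A)$. The sum of the differences $\Phi(\Sigma X_n)-\Phi(X_n)$ telescopes, and the left side of \eqref{claim} is $O(1/(N\eps)+\eps)=o(1)$.

Suppose that $\Phi$ has zero mean on each circle. Apply Theorem~\ref{random} to the normalized Lebesgue measure on $\cN$. The terms $\Phi(\varphi_{\theta_n}Y_n)$, up to stopping, are bounded martingale differences. Hence
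\begin{equation}\label{fwd}
\Big|\int\chi\,\Phi\,dm\Big|\le C_\Phi N^{-1/2}+O(\eps^2).
\end{equation}
Now reverse all velocities. This changes $\psi$ into $-\psi$ and $\varphi_\theta$ into $\varphi_{-\theta}$, and maps the section $\{\psi=A\}$ onto the entry section, preserving the flux. For $X_0\in\mathcal A_N$, the points $\Sigma X_{N-1},\dots,\Sigma X_0$ become successive entry points of one orbit. They lie in a slight enlargement of the reversed set $\cN$. Theorem~\ref{random}, applied to that set, gives the bound \eqref{fwd} for $\int\chi\,\Phi\circ\Sigma\,dm$ too. Subtracting the two and dividing by $\eps$ proves \eqref{claim}.

\medskip\noindent{\bf Step 2: few orbits of $\cC$ are confined.}
We show that for every $\delta'>0$ there is $t$ such that, for every $a_*$, for $K$ large and $\eps$ small,
\begin{equation}\label{few}
m\big(\mathcal A_{\lfloor t\eps^{-2}\rfloor}\cap\{(z,w)\in U'\}\big)\le\delta'.
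\end{equation}
Otherwise, \eqref{few} fails for $t=s^2$, for each integer $s$, with some $a_*$ and with arbitrarily small $\eps$. Choose $\eps$ so small that the error terms in \eqref{claim} and \eqref{fwd} tend to zero as $s\to\infty$, for a countable dense family of test functions. Let $\rho(p,w)$ be a weak$^*$ limit of the bounded functions $\int\chi\,d\eta$.

By \eqref{fwd}, $\rho$ is circle invariant. By \eqref{claim}, and since $\cX$ preserves volume, $\cX\rho=0$ over $\cD$ in the sense of distributions. By Lemma~\ref{kick}, $\cX$ differs from the Hamiltonian field of $W$ by a multiple of $\partial$. So, for almost every $w$,
\[
\{\rho,\Lambda\}=0,\qquad\{\rho,W\circ\varphi_\theta\}=0\quad\text{for all }\theta .
\]
It follows that $\rho$ is constant on each component of the steerable set. Averaging in $\theta$, we see also that $\rho$ is invariant under the secular flow. Finally $\rho=0$ for $a>M'$. By the definition of $\cC$, $\rho$ vanishes on $\cC$. Therefore $\int_{U'}\chi\,dm\to0$ along a subsequence.

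Take $X\in\mathcal A_{sN}$. If $X$ has $N-1$ successive preimages in $\cN$, then $\chi(X)=1$. Let $B$ be the set of the other points of $\mathcal A_{sN}$. The sets $\mathcal F^{jN}B$, $0\le j<s$, lie in $\cN$. They are disjoint, because the number of successive preimages in $\cN$ of a point of $\mathcal F^{jN}B$ is in $[jN,(j+1)N)$. So $m(B)\le C/s$. The left side of \eqref{few} is then at most $\int_{U'}\chi\,dm+C/s$, a contradiction.

\medskip\noindent{\bf Step 3: the ellipse does not shrink.}
Fix $t$ as in Step~2. The law of $X_0$ is dominated by a fixed multiple of a circle invariant law on $\{(z,w)\in U'\}\cap\cN$, with which we now work. Since $\cX\Lambda=\partial W$ has zero mean on circles, Lemma~\ref{kick} and Theorem~\ref{random} show that, where $q\ge3a$,
\begin{equation}\label{incr}
\xi_n:=\log\frac{a(Y_{n+1})}{a(Y_n)}\quad\text{satisfies}\quad|\xi_n|\le C\eps,\qquad\big|\mathbb E(\xi_n\mid\mathcal G_n)\big|\le C\eps^2 .
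\end{equation}
Here $C$ is independent of $a_*$, once $\eps$ is small.

Let $\Phi\ge0$ be a function of $\log(a/a_*)$ equal to $1$ for $a\le2a_*$ and to $0$ for $a\ge3a_*$. Its conditional mean increment is at most $C\eps^2$, and vanishes when $a(Y_n)\ge4a_*$. By \eqref{stat}, the probability that $a(Y_n)\le4a_*$ before the orbit leaves $\cN$ is at most $C\,{\rm vol}\{a\le5a_*\}+\eps^2\le Ca_*+\eps^2$. Summing over $n$, the probability that the orbit leaves $\cN$ through $a=a_*$ within $t\eps^{-2}$ steps is at most $Cta_*+o(1)$.

We choose $\delta'$, then $t$, then $a_*$, then $K$. With probability at least $1-\delta$, the orbit leaves $\cN$ within $t\eps^{-2}$ steps, and not through $a=a_*$. It cannot leave through the bounds on $w$ or $\eta$. So it leaves through $a=M'$ or through $\operatorname{dist}(z,w)=1/M'$. \hfill$\square$

\begin{remark}\label{sharp}
If $q>3a$ on $\overline U$, then \eqref{incr} and Doob's inequality show that $\log a_n$ changes by a small fixed amount $\varrho$ within $t\eps^{-2}$ steps with probability at most $Ct/\varrho^2+o(1)$. So the exponent $2$ cannot be lowered.
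\end{remark}

\section{Proof of Theorem~\ref{main2}}\label{proof2}

\noindent{\bf The limit process.}
Choose $\cN$ over a compact neighbourhood of $\Delta_0$ and of the image of $\overline U$. By Theorem~\ref{random} it suffices to study $Y_n$. Let $\Phi$ be a smooth function of $(I,w)$. The circle average of $\cX\Phi$ is $\{\Phi,\bW\}=0$. By \eqref{expand},
\[
\mathbb E\big(\Phi(Y_{n+1})-\Phi(Y_n)\mid\mathcal G_n\big)=\eps^2B(Y_n)+O(\eps^3),
\]
where $B$ is the circle average of $\frac12(\cX^2+\cX_2)\Phi$. The increments themselves are $O(\eps)$. So the rescaled stopped processes are tight.

We compute the average of $B$ along secular orbits. The field $\cX_2$ is symplectic on a set of the form (interval)$\times V$, because $2a<q$. Since $V=SO(3)$ has no real first cohomology, $\cX_2$ has a Hamiltonian $W_2$. If $\tilde\Phi(I)$ has compact support, then $\{\tilde\Phi,\Phi\}=0$, and integration by parts gives
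\[
\int\tilde\Phi\,\{\Phi,W_2\}\,d{\rm vol}=0,\qquad\int\tilde\Phi\,\cX^2\Phi\,d{\rm vol}=-\int\{\tilde\Phi,W\}\{\Phi,W\}\,d{\rm vol}.
\]
The volume projects to a constant multiple of $d\Lambda\,dJ$. Hence the secular average of $B$ is $\mathcal L\Phi$.

The secular orbits are closed, so there is a smooth function $\Phi_1$ on the chart with $\{\Phi_1,\bW\}=\mathcal L\Phi-B$. The conditional mean increment of $\Phi+\eps\Phi_1$ is then $\eps^2\mathcal L\Phi+O(\eps^3)$. Every limit point therefore solves the martingale problem for $\mathcal L$ until it leaves a neighbourhood of $\Delta_0$. The solution is unique up to that time, because the smooth non--negative matrix $D$ has a locally Lipschitz square root \cite[Theorem~5.2.3]{SV}. This proves (i).

For (ii), note that the increment of the ellipse of $Y_n$ is $\eps$ times the secular vector field, plus $\eps$ times a bounded martingale difference, plus $O(\eps^2)$. By Azuma's inequality, with probability tending to one, the second terms sum to at most $\eps^{1/3}$ on every window of length $O(1/\eps)$ before $t\eps^{-2}$. Gronwall's inequality concludes.

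\medskip\noindent{\bf The librations.}
The function $\bW$ is even in $G$ and in $g$. By \eqref{oct}, for small $a/q$ it has a non--degenerate maximum at $(G,g)=(0,\pi)$. This is the segment whose aphelion points towards the pericentre of $w$. The small closed level curves around it form a connected secular chart for each $w$. On each of them $g$ oscillates about $\pi$, and $G$ changes sign twice per period. They are perihelion librations.

The coefficients $D_{ij}$ are analytic, and $D_{\Lambda\Lambda}=\langle(\partial W)^2\rangle\not\equiv0$ by Proposition~\ref{nonconst}. Suppose $D_{JJ}\equiv0$. Then the flow of $W$ preserves $J$, and so it preserves the centre $\{J=0\}$. Hence the torque
\[
\{G,W\}=\int x\times\nabla_xR_0\,dt
\]
vanishes on the central segment, for all phases. By analyticity this holds for all $a<q/2$.

Let $2a\uparrow q$, and put $F=\nabla_x|x-y|^{-1}$. For $|t|\le1$ we have $|x-y|\ge c|t|$, because $x$ is on the axis of $w$. Also $\dot y=\omega_0y^\perp+O(|t|)$, where $\omega_0$ is the angular velocity at pericentre. Moreover $F\cdot y^\perp=y\times F=x\times F$, and $F\cdot(\dot x-\dot y)=\frac d{dt}|x-y|^{-1}$. Therefore
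\[
\int_{-1}^1F\cdot\dot x\,dt=\omega_0\int_{-1}^1x\times F\,dt+O\Big(1+\int_{-1}^1\frac{dt}{|x-y|}\Big).
\]
The contributions of the indirect term and of $|t|>1$ to $W$, to $\partial W$ and to the torque are bounded. Since the torque vanishes, we get $|\partial W|\le C(1+|W|)$, uniformly as $2a\uparrow q$. Now $W$ stays bounded at the phase for which $x(0)=0$. By Gronwall's inequality it stays bounded at all phases. But $W\to\infty$ at the phase for which $x(0)$ is the aphelion. This contradiction shows that $D_{JJ}\not\equiv0$. \hfill$\square$

\appendix
\section{Proof of Theorem~\ref{random}}\label{app}

We work in a fixed compact neighbourhood $\cN'$ of $\cN$. An {\it energy level} is a level set of $\mu h+\eps E$.

\medskip\noindent{\bf The excursion.}
Write $\mathcal F=\Xi\circ\Sigma$. On an energy level, $E$ and $\Theta$ are functions of $L$, with $dE/dL=-\mu/(\eps L^3)$. Thus
\[
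\Gamma:=-\frac{d\Theta}{dL}=\frac{3\Theta}L\big(1+O(\eps)\big)\asymp A^{3/2},\qquad\frac{d\log\Gamma}{dL}=O(1).
\]
We claim that, for a vector $\xi$ tangent to an energy level,
\begin{equation}\label{twist}
D\Xi\,\xi=-\Gamma\,\big(dL(\xi)+O(|\xi|/A)\big)\big(\partial+O(1/A)\big)+O(|\xi|).
\end{equation}
Let $\Theta_*$ be the value of $\Theta$ at the base point. Near that point, $\Xi$ is the composition of three maps: the flow from $\psi=A$ to $\psi=\Theta_*/2$, the change \eqref{relabel}, and the flow from $\psi=\Theta_*/2-\Theta$ to $\psi=-A$. For fixed end times, both flows are ${\rm id}+O(1/A)$ on a complex ball of fixed radius, by Lemma~\ref{labels}. So their derivatives are ${\rm Id}+O(1/A)$. The change \eqref{relabel} contributes an isometry and the term $\partial\,d\Theta$. The variation of the starting time of the second flow contributes $\mathcal V\,d\Theta$, where $\mathcal V=O(1/A)$. This proves \eqref{twist}.

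\medskip\noindent{\bf The critical set.}
Put $f=(L\circ\Sigma-L)/\eps$. By Lemma~\ref{kick}, $f=\partial W+O(\eps)$ on a fixed complex neighbourhood. By Proposition~\ref{nonconst} and compactness, there is $l$ such that, near each point of $\cN'$, some directional derivative of $\partial^2W$ of order at most $l$ is bounded away from zero. By Cauchy's inequalities the same holds for $\partial f$. Van der Corput's sublevel estimate then gives
\begin{equation}\label{sub}
m\big(\cN'\cap\{|\partial f|\le2\delta\}\big)\le C\delta^{1/l}.
\end{equation}
We take $\delta=A^{-1/10}$. Note that $\eps\delta\ge A^{-1/5}$.

\medskip\noindent{\bf Standard curves.}
The one--form $\varpi=\beta\cdot d\alpha$ on $P$ satisfies $\varpi(\partial)=1$. A $C^1$ curve $\gamma(\theta)$, $0\le\theta\le2\pi$, in the entry section is {\it standard} if it lies in an energy level and
\[
\varpi(\gamma')=1,\qquad|\gamma'-\partial|\le A^{-1/2}.
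\]
Orbits of the circle action are standard. A standard curve satisfies $\gamma(\theta)=\varphi_\theta\gamma(0)+O(A^{-1/2})$.

Along a standard curve, $\frac d{d\theta}L(\Sigma\gamma)=\eps\,\partial f+O(A^{-1/2})$. Where $|\partial f|\ge\delta$, \eqref{twist} therefore gives
\[
\varpi\big((\mathcal F\gamma)'\big)=-\eps\,\Gamma\,\partial f\,\big(1+O(A^{-3/10})\big),\qquad
\frac{(\mathcal F\gamma)'}{\varpi\big((\mathcal F\gamma)'\big)}=\partial+O(1/A).
\]
The first quantity has modulus at least $cA^{13/10}$. Cut each component of $\{\theta:|\partial f(\gamma(\theta))|>\delta\}$, from left to right, into intervals $I_j$ over which its integral is $\pm2\pi$. We have $|I_j|\le CA^{-13/10}$. After reparametrization, $\mathcal F\gamma(I_j)$ is a standard curve $\gamma^{(j)}$. On $I_j$, the functions $\Gamma$ and $\partial f$ have relative oscillation $O(1/A)$. So the change of parameter from $[0,2\pi]$ to $I_j$ has derivative
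\begin{equation}\label{dist}
\pm\frac{|I_j|}{2\pi}\big(1+O(A^{-1/4})\big).
\end{equation}
We call $\theta$ {\it exceptional} if it lies in no $I_j$. The piece left over in each component has length $O(A^{-13/10})$. Hence an exceptional $\theta$ either satisfies $|\partial f(\gamma(\theta))|\le2\delta$ or is within $1/A$ of $2\pi$.

\medskip\noindent{\bf The coupling.}
Disintegrate the law of $X_0$ into uniform laws on circles $\gamma_0$. Let $\theta_0,\theta_1,\dots$ be independent and uniform, and let $\mathcal G_n$ be generated by $\gamma_0,\theta_0,\dots,\theta_{n-1}$. We define a chain of standard curves, stopped on leaving $\cN'$. If $\theta_n\in I_j$, we put $\gamma_{n+1}=\gamma_n^{(j)}$. If $\theta_n$ is exceptional, $\gamma_{n+1}$ is the circle through $\Sigma\gamma_n(\theta_n)$. With $Y_n=\gamma_n(0)$, properties (a) and (b) hold.

The true orbit also determines a sequence of standard curves and of indices $j$, until its parameter is exceptional for the first time. Fix $\gamma_0$ and an itinerary $j_0,\dots,j_{n-1}$. By \eqref{dist}, on the event that the orbit follows this itinerary, its parameter on $\gamma_n$ has density
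\[
\frac1{2\pi}\prod_{k<n}\frac{|I_{j_k}|}{2\pi}\cdot\big(1+O(A^{-1/4})\big)^n .
\]
Without the last factor, this is the corresponding density for the chain. Stop both itineraries at the first exceptional step, at the exit from $\cN'$, or after $\lfloor\eps^{-3}\rfloor+1$ steps. Their laws differ by $O(\eps^{-3}A^{-1/4})$ in total variation, so we can couple them to agree outside an event of that probability.

By \eqref{stat} and \eqref{sub}, the true orbit has an exceptional step in this time with probability at most $C\eps^{-3}(\delta^{1/l}+1/A)$. If $K$ is large, the two probabilities add up to less than $\eps^2$. Outside these events, $X_n$ and $\gamma_n(\theta_n)$ lie in the same arc $\gamma_n(I_j)$. This proves (c). \hfill$\square$

\end{document}
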